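\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{enumitem}

\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\BBB}{\mathcal{B}}
\newcommand{\FFF}{\mathcal{F}}
\newcommand{\HHH}{\mathcal{H}}
\newcommand{\PPP}{\mathcal{P}}
\newcommand{\RRR}{\mathcal{R}}
\newcommand{\VVV}{\mathcal{V}}
\newcommand{\sv}{\mathsf{s}}
\newcommand{\Reg}{\mathrm{Reg}}
\newcommand{\Hyp}{\mathrm{Hyp}}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{thma}{Theorem}
\renewcommand{\thethma}{\Alph{thma}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
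\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Effective hyperbolicity on average]{Effective hyperbolicity on average: a sharp criterion for SRB measures of $C^r$ maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a $C^r$ diffeomorphism with $r>1$, in any dimension, we show that almost every point that is effectively hyperbolic on average lies in the basin of an SRB measure. The failure of domination enters the hypothesis with coefficient $1/(r-1)$, and this coefficient is optimal. The result strengthens the theorem of Climenhaga, Dolgopyat and Pesin. It also lowers the threshold $3k^2\bar R/(r-1)$ of Ben Ovadia and Burguet for the $k$th exponent to the sharp value $R_k/r$. Here $\bar R$ is the growth rate of $\|Df^{\pm n}\|$, and $R_k\le\bar R$ is the supremum of the $k$th exponent over invariant measures.
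\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Attractors and SRB measures}

Throughout, $M$ is a smooth Riemannian manifold of dimension $d\ge2$, and $f\colon U\to M$ is a $C^r$ embedding of a relatively compact open set $U\subset M$ with $X:=\overline{f(U)}\subset U$. The number $r\in(1,\infty]$ need not be an integer. All invariant measures live on the attractor $\Lambda=\bigcap_{n\ge0}f^n(U)$. Diffeomorphisms of closed manifolds correspond to $U=M$.

\begin{definition}
An invariant probability measure is an \emph{SRB measure} if almost every point has a positive Lyapunov exponent and no zero exponent, and the conditional measures on unstable manifolds are absolutely continuous with respect to leaf volume. The \emph{index} of an ergodic SRB measure is its number of positive exponents.
\end{definition}

The \emph{basin} of $\mu$ is the set of $x$ with $\frac1n\sum_{j<n}\delta_{f^jx}\to\mu$. The basin of an ergodic SRB measure has positive volume \cite{PuSh89}, so there are at most countably many such measures. We fix $1\le k\le d-1$ and write $\BBB_k$ for the union of the basins of those of index $k$. This is a Borel set, and $x\in\BBB_k$ if and only if $fx\in\BBB_k$.

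We are interested in deducing $x\in\BBB_k$ from the behavior of $Df$ along the forward orbit of $x$. Without a dominated splitting this is difficult, because the images of a disk can fold while their tangent vectors grow. Climenhaga, Dolgopyat and Pesin \cite{CDP16} showed that an SRB measure exists if, on a set of positive volume, expansion outweighs a ``defect from domination'' and the stable and unstable cones are rarely close to each other. They remark that their method gains nothing from smoothness beyond $C^2$. We determine the weight that the defect must be given for every $r$.

\subsection{Effective hyperbolicity on average}

Let $\hat U$ and $\hat X$ be the bundles of tangent $k$-planes over $U$ and $X$, and let $\hat f(x,E)=(fx,D_xf(E))$. For $\hat x=(x,E)$ put
\begin{align*}
a_n(\hat x)&=\min\{|D_xf^n(v)| : v\in E,\ |v|=1\},\\
b_n(\hat x)&=\big\|D_xf^n\colon T_xM/E\to T_{f^nx}M/D_xf^n(E)\big\|.
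\end{align*}
By the subadditive ergodic theorem, the invariant functions
\[
\chi^u=\lim_{n\to\infty}\tfrac1n\log a_n,\qquad \chi^\perp=\lim_{n\to\infty}\tfrac1n\log b_n
\]
are defined almost everywhere for every $\hat f$-invariant measure. They are the weakest exponent along $E$ and the strongest exponent across $E$. The Lyapunov exponents $\chi_1\ge\dots\ge\chi_d$ of $f$ are, with multiplicity, those on $E$ together with those on $TM/E$.

Write $t^+=\max(t,0)$, interpret $1/(r-1)$ and $1/r$ as $0$ when $r=\infty$, and set
\begin{equation}\label{eqn:chie}
\chi^e=\chi^u-\frac{(\chi^\perp-\chi^u)^+}{r-1},\qquad
\chi^h=\begin{cases}\chi^e&\text{if }\chi^\perp<0,\\ \min(\chi^e,0)&\text{if }\chi^\perp\ge0.\end{cases}
\end{equation}
Thus $\chi^e$ is expansion minus defect, and $\chi^h$ counts a positive value of $\chi^e$ only when it comes with transverse contraction. Let $\VVV(\hat x)$ be the set of weak* limit points of $\frac1n\sum_{j<n}\delta_{\hat f^j\hat x}$, and define $\VVV(x)$ in the same way using $f$.

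\begin{definition}
A point $\hat x\in\hat U$ is \emph{effectively hyperbolic on average} if $\int\chi^h\,d\hat\mu>0$ for some $\hat\mu\in\VVV(\hat x)$. It is \emph{effectively expanding on average} if $\int\chi^e\,d\hat\mu>0$ for some $\hat\mu\in\VVV(\hat x)$. We denote the sets of such points by $S^h\subset S^e$.
\end{definition}

One limit measure suffices, and it need not be ergodic or hyperbolic. The definition involves no stable direction and no angle.

\subsection{Main results}

As in \cite{BOB}, an invariant probability measure is a \emph{generalized $u$-Gibbs measure over $k$-disks} if it is an integral of measures, each absolutely continuous with respect to the volume on a $k$-disk that lies in an unstable manifold and has H\"older tangent planes.

\begin{thma}\label{thm:A}
Let $f$ be $C^r$ with $1<r\le\infty$, and let $1\le k\le d-1$.
\begin{enumerate}[label=\textup{(\alph*)}]
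\item For volume-almost every $(x,E)\in S^h$ we have $x\in\BBB_k$. In particular, if $S^h$ has positive volume in $\hat U$, then $\Lambda$ carries an SRB measure.
\item If $k=d-1$, the same holds with $S^e$ in place of $S^h$.
\item For any $k$, if $S^e$ has positive volume, then $\Lambda$ carries a generalized $u$-Gibbs measure over $k$-disks.
\end{enumerate}
\end{thma}

This follows from a version for a single submanifold $W$, whose induced volume we denote by $m_W$.

\begin{thma}\label{thm:B}
Let $f$ and $k$ be as above, and let $W\subset U$ be a $C^r$ submanifold of dimension $k$. For $x\in W$ write $\hat x=(x,T_xW)$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For $m_W$-almost every $x$ with $\hat x\in S^h$ we have $x\in\BBB_k$.
\item If $k=d-1$, the same holds with $S^e$ in place of $S^h$.
\item For any $k$, if $m_W\{x:\hat x\in S^e\}>0$, then $\Lambda$ carries a generalized $u$-Gibbs measure over $k$-disks.
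\end{enumerate}
\end{thma}

For every finite $r$ and every $k$, the existence statement in Theorem \ref{thm:A}(a) becomes false if the coefficient $1/(r-1)$ in \eqref{eqn:chie} is decreased, or if $\int\chi^h\,d\hat\mu=0$ is allowed. This is Theorem \ref{thm:sharp}.

\subsection{Related results}\label{sec:related}

The construction of invariant measures from the iterates of volume on a disk goes back to Pesin and Sinai \cite{PS82}. For dominated splittings, SRB measures were obtained from asymptotic expansion or contraction in \cite{BV00,ABV00,ADLP17,BY}. Three results without domination are closest to ours.

The first is the theorem of \cite{CDP16} for $C^{1+\alpha}$ maps, $\alpha\le1$, which rests on the Hadamard--Perron theorem of \cite{CP16}. A recent application is given in \cite{COSY}. Theorem \ref{thm:cones} below contains the two main theorems of \cite{CDP16} and improves them in three ways. The coefficient $1/\alpha$ of the defect becomes $1/(r-1)$ for all $r$, a lower limit becomes an upper limit, and almost every point satisfying the hypothesis is shown to lie in a basin. For $C^\infty$ maps, both the defect and the angle condition can be deleted.

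The second is Burguet's theorem for surfaces \cite{Bur24}: almost every point with $\varlimsup\frac1n\log\|D_xf^n\|>R_1/r$ lies in $\BBB_1$, where $R_1$ is the growth rate of $\sup\|Df^n\|$. For $C^\infty$ surface diffeomorphisms, existence was also proved by Buzzi, Crovisier and Sarig \cite{BCS23}.

The third is due to Ben Ovadia and Burguet \cite{BOB}, and is the strongest result of this kind known to us in higher dimensions. They introduce a pointwise $k$th exponent $\lambda_k$, recalled in \eqref{eqn:lambdak}, and assume
\begin{equation}\label{eqn:BOB}
\lambda_k(x)>\frac{3k^2}{r-1}\bar R,\qquad \bar R=\lim_{n\to\infty}\tfrac1n\log\max\big(\sup\|Df^n\|,\sup\|Df^{-n}\|\big).
\end{equation}
If this holds on a set of positive volume, they obtain a generalized $u$-Gibbs measure. Almost every such $x$ lies in $\BBB_k$ if $k=d-1$, or if $x$ satisfies a further condition which makes $\chi_{k+1}$ negative almost everywhere for every measure in $\VVV(x)$. They make no claim of sharpness for \eqref{eqn:BOB}. Since $\lambda_k\le\bar R$, it can hold only when $r>3k^2+1$. Theorem \ref{thm:exponents} replaces the right side of \eqref{eqn:BOB} by $R_k/r\le\bar R/r$. This applies for every $r>1$, agrees with Burguet's bound on surfaces, and is sharp for every $k$. In addition, even when $r=\infty$, the hypothesis of Theorem \ref{thm:A} asks for transverse contraction only on part of one limit measure.

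Necessary and sufficient conditions for $C^{1+\alpha}$ maps are given in \cite{BO21,CLP22}. These are of a different kind, since they assume recurrence to sets on which Pesin-type estimates already hold. We do not address finiteness of the set of SRB measures. Nor do we settle whether, in higher dimensions, it suffices for a $C^\infty$ map that the singular values of $D_xf^n$ have non-zero growth rates.

The applications are stated in \S\ref{sec:app}, and \S\ref{sec:overview} outlines the method and its sources. Theorems \ref{thm:A} and \ref{thm:B} are deduced in \S\ref{sec:main} from three propositions, whose proofs occupy \S\ref{sec:tech}. The applications are proved in \S\S\ref{sec:app-pf}--\ref{sec:sharp-pf}.

\section{Applications}\label{sec:app}

Put $R_j=\sup_\mu\int\chi_j^+\,d\mu$, where $\mu$ runs over the invariant probability measures. Then $\chi_j\le R_j$ almost everywhere for each such $\mu$.

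\subsection{Invariant cone families}

Consider the setting of \cite{CDP16}. On a forward-invariant set $A\subset U$ we are given measurable families of open cones $K^u(x)$ and $K^s(x)$ around complementary subspaces of dimensions $k$ and $d-k$, with
\[
Df(K^u(x))\subset K^u(fx),\qquad Df^{-1}(K^s(fx))\subset K^s(x).
\]
Let $\lambda^u(x)$ be the infimum of $\log|Df(v)|$ over unit vectors $v\in K^u(x)$, and let $\lambda^s(x)$ be the supremum over unit vectors $v\in K^s(x)$. Let $\theta(x)$ be the infimum of the angles between vectors of the two cones.

\begin{theorem}\label{thm:cones}
Let $A'$ be the set of $x\in A$ satisfying at least one of the following conditions.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The upper density of $\{n:\theta(f^nx)<\bar\theta\}$ tends to $0$ as $\bar\theta\to0$, and
\[
\varlimsup_{n\to\infty}\frac1n\sum_{j<n}\min\Big(\lambda^u-\frac{(\lambda^s-\lambda^u)^+}{r-1},\,-\lambda^s\Big)(f^jx)>0.
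\]
\item With no assumption on angles,
\[
\varlimsup_{n\to\infty}\frac1n\sum_{j<n}\min\Big(\lambda^u-\frac{R_1}{r},\,-\lambda^s\Big)(f^jx)>0.
\]
\end{enumerate}
Then volume-almost every point of $A'$ lies in $\BBB_k$. For any $k$-dimensional $C^r$ submanifold $W$, so does $m_W$-almost every $x\in A'\cap W$ with $T_xW\subset K^u(x)$.
\end{theorem}

Effective hyperbolicity in the sense of \cite{CDP16} is condition (i) with $r=1+\alpha\le2$ and with $\varliminf$ in place of $\varlimsup$.

\subsection{The sharp threshold for the $k$th exponent}

The exponent introduced in \cite{BOB} is $\lambda_k=\sup_{p\ge1}\lambda_{k,p}$, where
\begin{equation}\label{eqn:lambdak}
\lambda_{k,p}(x)=\varlimsup_{n\to\infty}\frac1n\Big(\log\|{\wedge^k}D_xf^n\|-\frac1p\sum_{j<n}\log\max_{0\le i<k}\|{\wedge^i}D_{f^jx}f^p\|\Big).
\end{equation}
Here $\|{\wedge^0}L\|=1$, so that $\lambda_1(x)=\varlimsup\frac1n\log\|D_xf^n\|$.

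\begin{theorem}\label{thm:exponents}
Let $Z=\{x\in U:\lambda_k(x)>R_k/r\}$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For almost every $x\in Z$, if $\chi_{k+1}<0$ almost everywhere for each $\mu\in\VVV(x)$, then $x\in\BBB_k$.
\item If $k=d-1$, then almost every $x\in Z$ lies in $\BBB_k$.
\item If $\Leb Z>0$, there is a generalized $u$-Gibbs measure over $k$-disks.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:sharp}
For every $1<r<\infty$ and $k\ge1$ there are a $C^r$ map $f$ as above, with $d=2k+1$, and a set $Z$ of positive volume such that:
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $f$ has no SRB measure, and $R_k=1$;
\item for $x\in Z$ we have $\lambda_k(x)\ge1/r$, and $\chi_k=1$ and $\chi_{k+1}<0$ almost everywhere for each $\mu\in\VVV(x)$;
\item for $x\in Z$ and almost every $k$-plane $E\subset T_xM$, some $\hat\mu\in\VVV(x,E)$ has $\int\chi^h\,d\hat\mu\ge0$, and this integral is positive if $1/(r-1)$ is replaced in \eqref{eqn:chie} by any $c\in[0,1/(r-1))$.
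\end{enumerate}
\end{theorem}

The folding near a homoclinic loop used in this example is a known mechanism, going back to Misiurewicz \cite{Mis73}. Burguet gave a borderline example with exponent $R_1/r$ on the interval \cite{Bur20} and announced one on surfaces \cite{Bur24}. We add a contracting coordinate that makes the folds transient, so that all SRB measures can be excluded.

\section{Overview of proofs of Theorems \ref{thm:A} and \ref{thm:B}}\label{sec:overview}

We iterate $g=f^p$ for a large $p$ and cut $g^n(W)$ into pieces, each of which becomes nearly flat in the $C^r$ sense after rescaling by its size. A point of $W$ chosen at random then determines a random sequence of sizes $\rho_n\le\eps$. The main estimate is
\[
\log\rho_{n+1}\ge\min(\log\eps,\ \log\rho_n+\phi_p)-\xi_n,
\]
where $\phi_p/p\to\chi^e$ and the random loss $\xi_n$ has conditional mean $O(\log p)$.

In \cite{CDP16} the curvature is controlled at every point under consideration. We control only the Taylor remainder of order $r$ in this way, which costs the defect divided by $r-1$. The Taylor polynomial can still produce sharp folds. These occur only where certain minors are small, and by the Remez inequality this happens on a set of small measure. The minors of orders $k-1$ and $k$ together determine the weakest expansion and the tangent plane, so we can follow the width of a piece rather than its volume. For this reason no factor depending on $k$ appears in the defect.

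If $\chi^e$ has positive mean, the sizes must often be comparable to $\eps$. A law of large numbers identifies the part of the empirical measure collected at those times with an average of smooth measures on unstable disks. If $\chi^h$ has positive mean, some of this part has negative transverse exponents, and so belongs to SRB measures.

Several ingredients are borrowed. Taylor approximation at a scale dictated by $r$ is Yomdin's idea \cite{Yom87}, although we do not use the Yomdin--Gromov algebraic lemma. Standard pairs and their use with martingales come from Dolgopyat \cite{Dol04} and Chernov and Dolgopyat \cite{CD09}. Lifting empirical measures to a Grassmann bundle, and separating the times of bounded geometry from the others, are central in \cite{Bur24,BCS23,BOB}. The passage to basins by density points and absolute continuity follows \cite{BV00,ABV00}. The main new step is Proposition \ref{prop:step}.

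\section{Proof of Theorems \ref{thm:A} and \ref{thm:B}}\label{sec:main}

\subsection{Reductions}

The relation $\hat\mu\in\VVV(\hat x)$ is Borel, and so are the integrals of $\chi^e$ and $\chi^h$ as functions of $\hat\mu$. Hence $S^e$ and $S^h$ are analytic sets, and are measurable for every Borel measure. In a chart, $\hat U$ is the product of an open subset of $\RR^d$ with a Grassmannian. Fix $E$ in the second factor and apply Theorem \ref{thm:B} to the affine planes parallel to $E$. Fubini's theorem then gives Theorem \ref{thm:A}.

As $r\to\infty$, the functions in \eqref{eqn:chie} converge uniformly to those for $r=\infty$. So the case $r=\infty$ of Theorem \ref{thm:B} follows from the cases $r=2,3,\dots$. From now on $r$ is finite. Replacing $W$ by $f(W)$, we also assume $W\subset X$.

\subsection{Subdividing the image of a plaque}

Put $s=r-1$ and $\alpha=\min(s,1)$, and let $q$ be the largest integer less than $s$. Write $[F]_\gamma$ for the $\gamma$-H\"older constant of $F$. On a closed cube $Q\subset\RR^k$ of side $\ell$ we use the scale-invariant $C^s$ norm
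\[
\|F\|_Q=\sum_{j=0}^q\ell^j\sup_Q|D^jF|+\ell^s\,[D^qF|_Q]_{s-q}.
\]
Linear maps carry the operator norm, and $I=[0,1]^k$.

Fix finitely many charts whose domains are closed coordinate balls with interiors covering $X$, and each of which extends to a larger closed ball in $U$. In this section and the next, $C$ denotes constants that depend only on $f$, $r$, $d$, the metric and these charts. \emph{They do not depend on the integer $p$.}

\begin{definition}
A \emph{plaque of size} $\rho\in(0,1]$ is a $C^1$ map $\sigma\colon I\to X$, together with one of the charts containing its image, such that in this chart
\[
\|\rho^{-1}D\sigma-J\|_I\le\tfrac14\quad\text{for some linear isometry }J\colon\RR^k\to\RR^d.
\]
The plaque is \emph{unstable} if $\sigma(I)\subset\Lambda$ and the Lipschitz constant of $f^{-n}\circ\sigma$ decays exponentially in $n$. A \emph{standard pair} $(\sigma,w)$ consists of a plaque and a probability density $w$ on $I$ with $[\log w]_\alpha\le1$.
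\end{definition}

Plaques are embeddings, and their lifts $\hat\sigma(t)=(\sigma(t),\im D\sigma(t))$ form an equicontinuous family. The densities satisfy $e^{-\sqrt k}\le w\le e^{\sqrt k}$. By the Arzel\`a--Ascoli theorem, the standard pairs of size at least a given $\rho_*>0$ form a compact space in the $C^1\times C^0$ topology.

Define continuous functions on $\hat X$ by
\[
N_p=\max_{0\le j\le p}\frac{b_j}{a_j}\ge1,\qquad \phi_p=\log a_p-\frac1s\log N_p.
\]
Then $|\phi_p|\le Cp$, and $\phi_p/p\to\chi^e$ wherever $\chi^u$ and $\chi^\perp$ exist.

\begin{proposition}\label{prop:step}
For each $p\ge2$ there is $\eps=\eps(p)\in(0,1]$ with the following property. For every plaque $\sigma$ of size $\rho\le\eps$ there are countably many $C^1$ embeddings $h_i\colon I\to I$ such that:
\begin{enumerate}[label=\textup{(\arabic*)}]
\item the sets $h_i(\operatorname{int}I)$ are disjoint and cover $I$ up to a null set;
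\item $|Dh_i|\le2^{-1/\alpha}$ and $[\log|\det Dh_i|]_\alpha\le\frac12$;
\item $f^p\circ\sigma\circ h_i$ is a plaque of some size $\rho_i'\le\eps$;
\item the function defined for $t\in h_i(\operatorname{int}I)$ by
\[
\xi_\sigma(t)=\log^+\frac{\min\big(\eps,\ \rho\, e^{\phi_p(\hat\sigma(t))}\big)}{\rho_i'}
\]
satisfies $\|\xi_\sigma\|_{L^2(I)}\le C\log p$.
\end{enumerate}
\end{proposition}

This is proved in \S\ref{sec:step-pf}.

\subsection{Recurrence to large scale}

We use the following form of the law of large numbers.

\begin{lemma}\label{lem:lln}
Let $(\FFF_n)$ be a filtration and let $(Y_n)$ be bounded in $L^2$. Suppose that for each $\delta>0$ there is $m\ge1$ such that every $Y_n$ is uniformly within $\delta$ of an $\FFF_{n+m}$-measurable variable. Then $\frac1n\sum_{j<n}(Y_j-\EE[Y_j\mid\FFF_j])\to0$ almost surely.
\end{lemma}

\begin{proof}
Replacing each $Y_j$ by its approximation changes the averages by at most $2\delta$. After this replacement, the terms with $j$ in a given residue class modulo $m$ are martingale differences bounded in $L^2$, so their averages tend to zero almost surely. Now let $\delta\to0$.
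\end{proof}

\begin{proposition}\label{prop:recurrence}
Fix $p\ge2$. Put $g=f^p$ and $\rho_*=\eps e^{-\max|\phi_p|}$, and let $\RRR$ be the space of standard pairs of size at least $\rho_*$. Let $W\subset X$ be a $k$-dimensional $C^r$ submanifold. Then the following holds for $m_W$-almost every $x$. Whenever $\frac1{n_i}\sum_{n<n_i}\delta_{\hat g^n\hat x}\to\hat\mu'$ with $n_i\to\infty$, there is a finite measure $\zeta$ on $\RRR$ such that, with $\hat\nu=\int\hat\sigma_*(w\,dt)\,d\zeta(\sigma,w)$,
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $\hat\nu\le\hat\mu'$;
\item $\int\phi_p^+\,d\hat\nu\ge\int\phi_p\,d\hat\mu'-C\log p$;
\item every plaque occurring in $\supp\zeta$ is unstable;
\item if $x\notin\BBB_k$, then every such plaque is a $C^1$ limit of plaques $\sigma'$ along which $\Leb\{t:\sigma'(t)\in\BBB_k\}\to0$.
\end{enumerate}
\end{proposition}

\begin{proof}
By rescaling local parametrizations, we can cover $W$ by the images of countably many plaques in $W$ of size at most $\eps$. Fix one of them, $\sigma_0$, and regard $x=\sigma_0(t)$ as a random point on the probability space $(I,\Leb)$.

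Apply Proposition \ref{prop:step} to $\sigma_0$, then to each resulting plaque, and so on. Almost every $t$ determines maps $h_{(1)},h_{(2)},\dots$ such that $t\in h^{(n)}(\operatorname{int}I)$, where $h^{(n)}=h_{(1)}\circ\dots\circ h_{(n)}$, and such that $\sigma_n=g^n\circ\sigma_0\circ h^{(n)}$ is a plaque of size $\rho_n\le\eps$. Let $\FFF_n$ be generated by the countable partition into the sets $h^{(n)}(\operatorname{int}I)$, and put
\[
t_n=(h^{(n)})^{-1}(t),\qquad \hat x_n=\hat g^n\hat x=\hat\sigma_n(t_n),\qquad \xi_n=\xi_{\sigma_n}(t_n).
\]
Given $\FFF_n$, the point $t_n$ has a density $w_n$ proportional to $|\det Dh^{(n)}|$. Proposition \ref{prop:step}(2) gives $[\log w_{n+1}]_\alpha\le\frac12[\log w_n]_\alpha+\frac12$, so $(\sigma_n,w_n)$ is a standard pair. In particular $\EE[\xi_n^2\mid\FFF_n]\le(C\log p)^2$.

On an atom of $\FFF_{n+m}$, the point $t_n$ stays in a set of diameter at most $2^{-m}\sqrt k$. So for a continuous function $\varphi$ on $\hat X$, the oscillation of $\varphi(\hat x_n)$ on such atoms tends to $0$ as $m\to\infty$, uniformly in $n$. The same is true of $\xi_n$, because $\rho_n$ and $\rho_{n+1}$ are $\FFF_{n+1}$-measurable and $\phi_p$ is continuous. Let $\one_n$ be the indicator of the event $\rho_n\ge\rho_*$. Apply Lemma \ref{lem:lln} to $\xi_n$, and to $\one_n\varphi(\hat x_n)$ for a countable dense set of $\varphi$. We find that almost surely
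\begin{gather}
\varlimsup_{n\to\infty}\frac1n\sum_{j<n}\xi_j\le C\log p,\label{eqn:xi}\\
\frac1n\sum_{j<n}\one_j\big(\delta_{\hat x_j}-(\hat\sigma_j)_*(w_j\,dt)\big)\to0\quad\text{weak*}.\label{eqn:equi}
\end{gather}
The atoms of $\FFF_n$ shrink to points and $\BBB_k$ is invariant. By the martingale convergence theorem, almost surely
\begin{equation}\label{eqn:levy}
\int_{\sigma_n^{-1}(\BBB_k)}w_n\,dt=\EE[\one_{\BBB_k}(x)\mid\FFF_n]\to\one_{\BBB_k}(x).
\end{equation}

Fix $t$ satisfying \eqref{eqn:xi}--\eqref{eqn:levy}, and a sequence $n_i$ as in the statement. After passing to a subsequence, $\frac1{n_i}\sum_{n<n_i}\one_n\delta_{(\sigma_n,w_n)}$ converges to a measure $\zeta$ on $\RRR$. By \eqref{eqn:equi} we have $\hat\nu=\lim\frac1{n_i}\sum_{n<n_i}\one_n\delta_{\hat x_n}$, which proves (1).

The definition of $\xi_n$ gives
\[
\log\rho_{n+1}\ge\min\big(\log\eps,\ \log\rho_n+\phi_p(\hat x_n)\big)-\xi_n.
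\]
If $\rho_n<\rho_*$, the minimum equals its second entry. In all cases it is at least $\log\rho_n+\min(0,\phi_p(\hat x_n))$. Therefore
\[
\one_n\,\phi_p^+(\hat x_n)\ge\phi_p(\hat x_n)-\xi_n-(\log\rho_{n+1}-\log\rho_n).
\]
Averaging over $n<n_i$, and using $\rho_{n_i}\le\eps$ and \eqref{eqn:xi}, we get (2).

Each point of $\supp\zeta$ is a limit of $(\sigma_n,w_n)$ along some sequence $n\to\infty$. Now $\sigma_n(I)\subset g^n(X)$, and for $j\le n$ the map
\[
g^{-j}\circ\sigma_n=\sigma_{n-j}\circ h_{(n-j+1)}\circ\dots\circ h_{(n)}
\]
has Lipschitz constant at most $C2^{-j}$. Passing to the limit gives (3). Finally, (4) follows from \eqref{eqn:levy} and the lower bound on $w_n$.
\end{proof}

\subsection{From unstable plaques to SRB measures}

Let $\Reg_k\subset\Lambda$ be the set of Lyapunov regular points with exactly $k$ positive exponents. Let $\Hyp_k\subset\Reg_k$ consist of those whose other exponents are negative. The next two statements follow from Pesin theory and are proved in \S\S\ref{sec:ac-pf}--\ref{sec:basin-pf}.

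\begin{proposition}\label{prop:ac}
Let $\mu$ be an invariant probability measure. Let $\nu=\int\sigma_*(w\,dt)\,d\zeta$, where $\zeta\ne0$ is a finite measure on standard pairs with unstable plaques, and suppose that $\nu\ll\mu$. Then there is a generalized $u$-Gibbs measure over $k$-disks. Moreover, $\nu$-almost every $y\in\Reg_k$ lies in the basin of an ergodic measure that has the same exponents as $y$ and has absolutely continuous conditional measures on unstable manifolds.
\end{proposition}

\begin{proposition}\label{prop:basin}
Let $\sigma$ be an unstable plaque such that $\sigma^{-1}(\BBB_k\cap\Hyp_k)$ has positive measure. Then there is $c>0$ such that $\Leb\{t:\sigma'(t)\in\BBB_k\}\ge c$ for every plaque $\sigma'$ sufficiently $C^1$ close to $\sigma$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:B}]
For $m_W$-almost every $x$, the conclusion of Proposition \ref{prop:recurrence} holds at the point $f^lx$ of $f^l(W)$ for all $p\ge2$ and $l\ge0$. Fix such an $x$. Let $\hat\mu\in\VVV(\hat x)$ be the limit along times $m_i$, and let $\mu$ be its projection to $M$. By bounded convergence,
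\[
e_p:=\int|\phi_p/p-\chi^e|\,d\hat\mu\to0.
\]

Given $p$, put $n_i=\lfloor m_i/p\rfloor$. Pass to a subsequence along which $\frac1{n_i}\sum_{n<n_i}\delta_{\hat f^{pn+l}\hat x}$ converges to a measure $\hat\mu_l$ for each $0\le l<p$. Then $\hat\mu_l=\hat f^l_*\hat\mu_0$ and $\hat\mu=\frac1p\sum_l\hat\mu_l$. So a bounded invariant function has the same integral for each $\hat\mu_l$ as for $\hat\mu$. Choose $l$ with $\int|\phi_p/p-\chi^e|\,d\hat\mu_l\le e_p$, and take $\zeta$ and $\hat\nu\le\hat\mu_l$ from Proposition \ref{prop:recurrence} at $f^lx$. With $e_p'=2e_p+Cp^{-1}\log p$, part (2) of that proposition gives
\begin{equation}\label{eqn:mass-e}
\int(\chi^e)^+\,d\hat\nu\ge\int\chi^e\,d\hat\mu-e_p'.
\end{equation}
The function $\chi^e-\chi^h=(\chi^e)^+\one_{\{\chi^\perp\ge0\}}$ is non-negative and invariant, so its integral for $\hat\nu$ is at most its integral for $\hat\mu$. Subtracting this inequality from \eqref{eqn:mass-e} yields
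\begin{equation}\label{eqn:mass-h}
\int_{\{\chi^\perp<0\}}(\chi^e)^+\,d\hat\nu\ge\int\chi^h\,d\hat\mu-e_p'.
\end{equation}
Note that $e_p'\to0$, and that the projection $\nu$ of $\hat\nu$ satisfies $\nu\le p\mu$.

If $\int\chi^e\,d\hat\mu>0$, then $\nu\ne0$ for large $p$ by \eqref{eqn:mass-e}, and Proposition \ref{prop:ac} proves (c).

Suppose that $\int\chi^h\,d\hat\mu>0$. For large $p$, \eqref{eqn:mass-h} shows that $\hat\nu\{\chi^u>0>\chi^\perp\}>0$, and hence $\nu(\Hyp_k)>0$. By Proposition \ref{prop:ac} we get $\nu(\BBB_k\cap\Hyp_k)>0$. So some plaque in $\supp\zeta$ satisfies the hypothesis of Proposition \ref{prop:basin}. If $f^lx$ were not in $\BBB_k$, this would contradict Proposition \ref{prop:recurrence}(4). Hence $x\in\BBB_k$, which proves (a).

Finally, suppose that $k=d-1$ and $\int\chi^e\,d\hat\mu>0$. For large $p$, \eqref{eqn:mass-e} shows that $\nu$ gives positive weight to the points with at least $d-1$ positive exponents. An ergodic measure with $d$ positive exponents is carried by a repelling periodic orbit \cite{BP07}. There are countably many such orbits and $\nu$ has no atoms, so $\nu(\Reg_k)>0$. The ergodic measures given by Proposition \ref{prop:ac} have entropy equal to the sum of their positive exponents \cite{LS82,BP07}. By Ruelle's inequality for $f^{-1}$ \cite{Rue78}, each of them has a negative exponent. Thus $\nu(\Hyp_k)>0$, and we conclude as in (a).
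\end{proof}

\section{Proof of intermediate technical results}\label{sec:tech}

\subsection{Proof of Proposition \ref{prop:step}}\label{sec:step-pf}

We use four properties of the norms $\|\cdot\|_Q$, where $Q\subset I$ is a cube of side $\ell$. The letter $C'$ denotes constants that depend only on $d$ and $r$.
\begin{enumerate}[label=\textup{(N\arabic*)}]
\item\label{N1} $\|FG\|_Q\le C'\|F\|_Q\|G\|_Q$. If $F$ is scalar and $\|F-1\|_Q\le1/C'$, then $\|1/F-1\|_Q\le C'\|F-1\|_Q$.
\item\label{N2} If $t\in Q'\subset Q$ and $Q'$ has side $\vartheta\ell$, then $\|F-F(t)\|_{Q'}\le C'\vartheta^\alpha\|F\|_Q$.
\item\label{N3} There is a polynomial $P$ of degree at most $q$ with $\|F-P\|_Q\le C'\ell^s\|F\|_I$.
\item\label{N4} If $h\colon I\to Q$ satisfies $Dh=\Xi\circ h$ with $\|\Xi\|_Q\le\ell$, then $\|F\circ h\|_I\le C'\|F\|_Q$.
\end{enumerate}
The first three follow from the Leibniz rule, the mean value theorem and Taylor's formula. For \ref{N4}, rescale so that $\ell=1$. Then $h$ is $1$-Lipschitz, and $D^j(F\circ h)=F_j\circ h$ for $j\le q$, where $F_0=F$ and $F_{j+1}=DF_j\cdot\Xi$. By induction the $C^{s-j}$ norm of $F_j$ is at most $C'\|F\|_Q$.

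\subsubsection*{Step 1: linear algebra}
Write $\sv_1\ge\sv_2\ge\cdots$ for singular values, so that $|{\wedge^j}T|=\sv_1(T)\cdots\sv_j(T)$. Let $L$ be an invertible $d\times d$ matrix, $E$ a $k$-plane, and $\pi$ the orthogonal projection onto $LE$. Put
\[
N(L,E)=\max\Big(\frac{|(\Id-\pi)L|}{\sv_k(L|_E)},\ |L^{-1}\pi L|\Big)\ge1.
\]

\begin{lemma}\label{lem:linear}
\textup{(a)} If $(x,E)\in\hat X$ and $L$ is $D_xf^p$ written in our charts, then $N(L,E)\le CpN_p(x,E)$.

\textup{(b)} Let $L$ be any invertible matrix, and let $V,B\colon\RR^k\to\RR^d$ be linear maps with $\sv_k(V)\ge\frac12$ and $|B|\le1/(4N(L,\im V))$. Then $|{\wedge^j}(L(V+B))|\le2^j|{\wedge^j}(LV)|$ for $j\le k$.
\end{lemma}

\begin{proof}
(a) The first entry of the maximum is at most $Cb_p/a_p$. For the second, let $L_j=D_xf^j$ and let $\pi_j$ be the orthogonal projection onto $L_jE$. Here we use the chart metrics for $j=0,p$ and the Riemannian metric for other $j$. Since $Df\circ\pi_j$ has image $L_{j+1}E$,
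\[
L_{j+1}^{-1}\pi_{j+1}L_{j+1}-L_j^{-1}\pi_jL_j=L_{j+1}^{-1}\pi_{j+1}\,Df\,(\Id-\pi_j)L_j.
\]
The right side has norm at most $Cb_j/a_{j+1}\le CN_p$. Sum over $j<p$.

(b) Let $E=\im V$ and $N=N(L,E)$. Write $L(V+B)=LV(\Id+B_1)+B_2$, where $B_1=V^{-1}L^{-1}\pi LB$ and $B_2=(\Id-\pi)LB$. Then
\[
|B_1|\le2N|B|\le\tfrac12,\qquad |B_2|\le N\sv_k(L|_E)|B|\le\tfrac12\sv_k(LV).
\]
Hence $\sv_i(L(V+B))\le\frac32\sv_i(LV)+|B_2|\le2\sv_i(LV)$ for $i\le k$.
\end{proof}

\subsubsection*{Step 2: freezing the derivative}
Let $g=f^p$ and let $\sigma$ be a plaque of size $\rho\le\eps$. If $\eps$ is small, then $g(\sigma(I))$ lies in one chart. We work in this chart and in the chart of $\sigma$. Put
\[
L=Dg(\sigma(0)),\qquad T=\rho^{-1}D(g\circ\sigma),\qquad V=L^{-1}T,\qquad N(t)=N(L,\im V(t)).
\]
For fixed $p$, the map $y\mapsto Dg(\sigma(0)+\rho y)-L$ has $C^s$ norm $O(\rho^\alpha)$ on the ball of radius $2\sqrt k$. Therefore $\|V-\rho^{-1}D\sigma\|_I\to0$ as $\eps\to0$, uniformly in $\sigma$. Also, $\log N(\cdot,\cdot)$ is uniformly continuous on compact sets. Using Lemma \ref{lem:linear}(a), we can thus choose $\eps=\eps(p)$ so that $\|V-J\|_I\le\frac12$ and, for all $t\in I$,
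\begin{equation}\label{eqn:frozen}
N(t)\le CpN_p(\hat\sigma(t)),\qquad \sv_k(T(t))\ge C^{-1}a_p(\hat\sigma(t)).
\end{equation}
In particular $\log N(t)\le Cp$.

\subsubsection*{Step 3: the subdivision}
Let $\omega_j=\wedge^jT$, with $\omega_0=1$. Let $\eta\in(0,\frac13)$ be a small number, to be fixed in this step in terms of $d$ and $r$. Call a dyadic cube $Q\subset I$ \emph{flat} if there is $t_Q\in Q$ such that
\begin{equation}\label{eqn:flat}
\|\omega_j-\omega_j(t_Q)\|_Q\le\eta|\omega_j(t_Q)|\quad\text{for }j=k-1,k.
\end{equation}
The functions $\omega_j$ do not vanish, so by \ref{N2} every point lies in a flat cube. The maximal flat cubes therefore partition $I$ up to a null set.

Fix a maximal flat cube $Q$, of side $\ell$. Put $a_Q=\sv_k(T(t_Q))$. Since $\sv_k(T)=|\omega_k|/|\omega_{k-1}|$, we have
\begin{equation}\label{eqn:aQ}
\sv_k(T(t))\le2a_Q\quad\text{for }t\in Q.
\end{equation}
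Let $J_Q\colon\RR^k\to\RR^d$ be an isometry onto $\im T(t_Q)$, and let $H=J_Q^*T$. Use orthonormal coordinates in which $J_Q$ is the inclusion of the first $k$ coordinates. Then $\det H$ is one of the $k\times k$ minors of $T$. At $t_Q$ it equals $\pm|\omega_k(t_Q)|$, and the other $k\times k$ minors vanish there. By Cramer's rule, the non-zero entries of $TH^{-1}-J_Q$ are, up to sign, some of those other minors divided by $\det H$. The entries of $H^{-1}$ are, up to sign, $(k-1)\times(k-1)$ minors of $T$ divided by $\det H$. So \eqref{eqn:flat} and \ref{N1} give, for small $\eta$,
\begin{equation}\label{eqn:cramer}
\Big\|\frac{\det H}{\det H(t_Q)}-1\Big\|_Q\le C'\eta,\qquad
\|TH^{-1}-J_Q\|_Q\le C'\eta,\qquad
\|H^{-1}\|_Q\le\frac{C'}{a_Q}.
\end{equation}

The map $\Phi=J_Q^*\circ g\circ\sigma\colon Q\to\RR^k$ has derivative $\rho H$, so it is a local diffeomorphism. We do not need it to be injective. Put
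\[
\rho_Q=\min(\eps,\ \eta\rho a_Q\ell).
\]
A \emph{branch} is a continuous map $\tilde h\colon\Delta\to\operatorname{int}Q$ with $\Phi\circ\tilde h=\Id$, where $\Delta=v_0+\rho'I$ is a closed dyadic cube of $\RR^k$ of side $\rho'\le\rho_Q$. Suppose that the images of the interiors of two branches meet. Then one domain contains the other and the two maps agree at a point, so by uniqueness of lifts one branch extends the other. Every branch extends to a maximal one, since $\rho'\le\rho_Q$, and the sets $\tilde h(\operatorname{int}\Delta)$ for maximal branches are disjoint.

For each maximal flat cube and each maximal branch, put $h(v)=\tilde h(v_0+\rho'v)$. These are the maps $h_i$. We have $Dh=\Xi\circ h$ with $\Xi=(\rho'/\rho)H^{-1}$, and $\|\Xi\|_Q\le C'\eta\ell$. Moreover
\[
(\rho')^{-1}D(g\circ\sigma\circ h)=(TH^{-1})\circ h,\qquad \det Dh=\frac{(\rho'/\rho)^k}{(\det H)\circ h}.
\]
By \eqref{eqn:cramer} and \ref{N4}, for small $\eta$ each of
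\[
\sup|Dh|,\qquad[\log|\det Dh|]_\alpha,\qquad\|(\rho')^{-1}D(g\circ\sigma\circ h)-J_Q\|_I
\]
is at most $C'\eta$. We fix $\eta$ small enough that (2) and (3) follow, with $\rho_i'=\rho'$.

Now take $t\in\operatorname{int}Q$ such that no coordinate of $\Phi(t)$ is a dyadic rational. This excludes only a null set. Let $\partial(t)=\dist(t,\partial Q)$. Since $|(D\Phi)^{-1}|\le C'/(\rho a_Q)$, every segment that starts at $\Phi(t)$ and is shorter than $\rho a_Q\partial(t)/C'$ lifts to a path in $\operatorname{int}Q$ starting at $t$. These lifts define a continuous right inverse of $\Phi$ on the open ball of that radius. Restricting it to a dyadic cube around $\Phi(t)$ gives a branch. This proves (1), and shows that the maximal branch whose image contains $t$ has side
\begin{equation}\label{eqn:side}
\rho'\ge C^{-1}\min\big(\rho_Q,\ \rho a_Q\partial(t)\big)\ge C^{-1}\rho_Q\,\partial(t)/\ell.
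\end{equation}

\subsubsection*{Step 4: most flat cubes are large}
Let $\ell(t)$ be the side of the maximal flat cube containing $t$, and let $m_0=k(q+1)$. We claim that for every $K\ge1$,
\begin{equation}\label{eqn:tail}
\Leb\big\{t:\ell(t)<C^{-1}K^{-1/\alpha}N(t)^{-1/s}\big\}\le CpK^{-1/m_0}.
\end{equation}
We use the Remez inequality of Brudnyi and Ganzburg \cite{BG73}: a real polynomial $F$ of degree at most $m_0$ on a cube $Q\subset\RR^k$ satisfies
\begin{equation}\label{eqn:remez}
\Leb\{t\in Q:|F(t)|<K^{-1}\textstyle\sup_Q|F|\}\le4kK^{-1/m_0}\Leb Q.
\end{equation}

Let $Q\subset I$ be any dyadic cube, of side $\kappa$. By \ref{N3} we can write $V=P+\delta S$ on $Q$, where $P$ is a polynomial of degree at most $q$, $\|S\|_Q\le1$, and $\delta=C_1\kappa^s$ with $C_1=C_1(d,r)\ge1$. For $j=k-1,k$ and a $d\times k$ matrix $Y$, put
\[
\Omega_j(t,Y)=\wedge^j\big(L(P(t)+\delta Y)\big),\qquad M_j=\max\{|\Omega_j(t,Y)|:t\in Q,\ |Y|\le1\}.
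\]
This is a polynomial in $(t,Y)$ of degree at most $m_0$. When $Q$ is rescaled to $I$, its coefficients are at most $C'M_j$, by the equivalence of norms on a finite-dimensional space. Since $\omega_j(t)=\Omega_j(t,S(t))$, \ref{N1} gives
\begin{equation}\label{eqn:omegaM}
\|\omega_j\|_Q\le C'M_j.
\end{equation}
Choose a matrix $Y_j$ at which the maximum $M_j$ is attained, and a linear functional of norm one that realizes this maximum. Apply \eqref{eqn:remez} to the composition of this functional with $\Omega_j(\cdot,Y_j)$. We obtain a set $Q^{\mathrm{bad}}\subset Q$ of measure at most $8kK^{-1/m_0}\Leb Q$, outside which $M_j\le K|\Omega_j(t,Y_j)|$ for both values of $j$.

Suppose that $t\in Q\setminus Q^{\mathrm{bad}}$ and that
\begin{equation}\label{eqn:kappa}
8C_1\kappa^sN(t)\le1.
\end{equation}
Then $P(t)+\delta Y_j$ is within $2\delta\le1/(4N(t))$ of $V(t)$. Lemma \ref{lem:linear}(b) gives $|\Omega_j(t,Y_j)|\le2^k|\omega_j(t)|$, and \eqref{eqn:omegaM} then gives $\|\omega_j\|_Q\le C'K|\omega_j(t)|$. By \ref{N2}, the point $t$ lies in a flat dyadic subcube of $Q$ of side at least $C^{-1}K^{-1/\alpha}\kappa$.

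For each $t$, use the largest dyadic $\kappa$ satisfying \eqref{eqn:kappa}. Then $\kappa\ge C^{-1}N(t)^{-1/s}$. Since $\log N(t)\le Cp$, at most $Cp$ values of $\kappa$ occur. For each value, the sets $Q^{\mathrm{bad}}$ have total measure at most $8kK^{-1/m_0}$. This proves \eqref{eqn:tail}.

\subsubsection*{Step 5: the loss}
Put
\[
Z_1(t)=\log^+\frac{N(t)^{-1/s}}{\ell(t)},\qquad Z_2(t)=\log\frac{\ell(t)}{\partial(t)}.
\]
By \eqref{eqn:frozen} and \eqref{eqn:aQ}, the maximal flat cube $Q$ containing $t$ satisfies
\[
a_Q\ell(t)\ge C^{-1}p^{-1/s}e^{\phi_p(\hat\sigma(t))-Z_1(t)}.
\]
Together with \eqref{eqn:side}, this gives $\xi_\sigma\le C\log p+Z_1+Z_2$. Let $u\ge0$. Taking $K=(pe^u)^{m_0}$ in \eqref{eqn:tail} gives $\Leb\{Z_1>C(\log p+u)\}\le Ce^{-u}$. Measuring the boundary layer of each cube gives $\Leb\{Z_2>u\}\le2ke^{-u}$. These two bounds imply (4). \qed

\subsection{Proof of Proposition \ref{prop:ac}}\label{sec:ac-pf}

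Let $G=\bigcup_{n\in\ZZ}f^n\{y\in\Lambda:\frac{d\nu}{d\mu}(y)>0\}$. The measure $\mu|_G$ is non-zero, invariant, and equivalent to $\tilde\nu=\sum_{n\in\ZZ}2^{-|n|}f^n_*\nu$. It is therefore an integral of absolutely continuous measures on the disks $f^n\sigma(I)$. Such a disk lies in the unstable manifold
\[
W^u(y)=\{z\in\Lambda:\varlimsup\tfrac1j\log d(f^{-j}y,f^{-j}z)<0\}
\]
of each of its regular points $y$. So the normalization of $\mu|_G$ is a generalized $u$-Gibbs measure.

Now let $\mu'=\mu|_{G\cap\Reg_k}$. We may assume $\mu'\ne0$, since $\nu|_{\Reg_k}\ll\mu'$. For $y\in\Reg_k$, the set $W^u(y)$ is an injectively immersed $k$-manifold, and its volume is the restriction of the Hausdorff measure $\HHH^k$. By \cite{LS82} (see also \cite{BP07}) there is a measurable partition $\PPP$ such that, for $\mu'$-almost every $y$, the atom $\PPP(y)$ lies in $W^u(y)$ and contains a neighborhood of $y$ in $W^u(y)$. Let $\mu'_y$ be the conditional measures. Choose a Borel set $G'\subset\Reg_k$ of full $\mu'$-measure on which these properties hold and on which $y\mapsto\mu'_y$ is Borel and constant along atoms. Put
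\[
Z=\{y\in G':\varlimsup_{\delta\to0}\delta^{-k}\mu'_y(B(y,\delta))=\infty\}.
\]

For a finite Borel measure, the set of points of infinite upper $k$-density is $\HHH^k$-null, and the restriction of the measure to the complement of this set is absolutely continuous with respect to $\HHH^k$ \cite[Theorem 6.9]{Mat95}. Thus $Z$ meets each atom in an $\HHH^k$-null set. An unstable manifold contains at most countably many atoms with non-empty interior, so $\HHH^k(Z\cap W^u(y))=0$ for every $y\in Z$. It follows that $Z$ meets each disk $f^n\sigma(I)$ in a null set. Hence $\tilde\nu(Z)=0$, so $\mu'(Z)=0$, and so $\mu'_y\ll\HHH^k$ for $\mu'$-almost every $y$.

Backward Birkhoff averages of continuous functions are constant on unstable manifolds. Hence $\PPP$ refines the partition into ergodic components, modulo null sets. Almost every ergodic component of $\mu'$ therefore has the $\mu'_y$ as its conditional measures. Finally, $\mu'$-almost every point lies in the basin of its own component and has the same exponents as that component. \qed

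\subsection{Proof of Proposition \ref{prop:basin}}\label{sec:basin-pf}

We use Pesin's stable manifold and absolute continuity theorems in the following form; see \cite[Chapters 7 and 8]{BP07} and \cite{PuSh89}. The set $\Hyp_k$ is covered by countably many regular sets. On each of them the local stable manifolds $V^s(y)$ have uniform size and depend continuously on $y$ in the $C^1$ topology. The holonomy along these manifolds between two nearby transversals is absolutely continuous. Its Jacobian is bounded above and below in terms of the regular set and of bounds on the transversality and the $C^{1+\alpha}$ geometry of the transversals.

Choose a compact set $\Gamma\subset\sigma(\operatorname{int}I)\cap\BBB_k\cap\Hyp_k$ of small diameter, with $\HHH^k(\Gamma)>0$, inside one regular set. At $y\in\Gamma$, the tangent plane of $\sigma$ contracts exponentially under backward iteration. It is therefore the unstable space of $y$, and is transverse to $V^s(y)$. By compactness, every plaque $\sigma'$ close enough to $\sigma$ is a transversal to $\{V^s(y):y\in\Gamma\}$, with uniform bounds. So the holonomy image of $\Gamma$ in $\sigma'(I)$ has volume bounded below. This image lies in $\BBB_k$, because a basin contains the stable manifolds of its points. \qed

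\section{Proof of Theorems \ref{thm:cones} and \ref{thm:exponents}}\label{sec:app-pf}

In this section $r=\infty$ is allowed again. We write $r'=1+1/(r-1)$.

\subsection{Proof of Theorem \ref{thm:cones}}

We show that $\hat x=(x,E)\in S^h$ whenever $x\in A'$ and $E\subset K^u(x)$. Such planes form a non-empty open set for each $x$, so the theorem then follows from Theorems \ref{thm:A} and \ref{thm:B} and Fubini's theorem.

Let $\bar\lambda>0$ be the upper limit in (i) or (ii). Choose $\hat\mu\in\VVV(\hat x)$ along times that realize it. Fix $p$ and put
\[
u_j=\sum_{i=j}^{j+p-1}\lambda^u(f^ix),\qquad v_j=\sum_{i=j}^{j+p-1}\lambda^s(f^ix).
\]
Invariance of $K^u$ gives $\log a_p(\hat f^j\hat x)\ge u_j$. Let $F_j$ be the preimage under $D_{f^jx}f^p$ of a $(d-k)$-plane in $K^s(f^{j+p}x)$. Invariance of $K^s$ gives $F_j\subset K^s(f^jx)$ and $\|Df^p|_{F_j}\|\le e^{v_j}$.

\emph{Case} (i). The function $\Psi(u,v)=\min(u,\,u-\frac{v-u}{r-1},\,-v)$ is Lipschitz, positively homogeneous, superadditive, non-decreasing in $u$ and non-increasing in $v$. The summand in (i) is $\Psi(\lambda^u,\lambda^s)$. If $\theta(f^jx)\ge\bar\theta$, every unit vector of $T_{f^jx}M/Df^j(E)$ has a representative in $F_j$ of length at most $1/\sin\bar\theta$. For these $j$ we get $\log b_p(\hat f^j\hat x)\le v_j+|\log\sin\bar\theta|$, and so
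\[
\Psi(\log a_p,\log b_p)(\hat f^j\hat x)\ge\sum_{i=j}^{j+p-1}\Psi(\lambda^u,\lambda^s)(f^ix)-C|\log\sin\bar\theta|.
\]
For the other $j\ge1$, the same holds with $Cp$ as the error term. Let $\delta(\bar\theta)$ be the upper density of those $j$. Averaging gives
\[
\int\Psi\big(\tfrac1p\log a_p,\tfrac1p\log b_p\big)\,d\hat\mu\ge\bar\lambda-\tfrac Cp|\log\sin\bar\theta|-C\delta(\bar\theta).
\]
Letting $p\to\infty$ and then $\bar\theta\to0$, we obtain $\int\Psi(\chi^u,\chi^\perp)\,d\hat\mu\ge\bar\lambda$. Since $\Psi(\chi^u,\chi^\perp)=\min(\chi^e,-\chi^\perp)\le\chi^h$, we have $\hat x\in S^h$.

\emph{Case} (ii). The min-max formula for singular values gives $\sv_{k+1}(D_{f^jx}f^p)\le e^{v_j}$. Averaging as before, now with no error terms, and letting $p\to\infty$, we get
\[
\int\psi\,d\hat\mu\ge\bar\lambda,\qquad\text{where }\psi=\min(\chi^u-R_1/r,\,-\chi_{k+1}).
\]
Since $\chi^u$ and $\chi^\perp$ are at most $R_1$,
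\[
\chi^e\ge\chi^u-\frac{R_1-\chi^u}{r-1}=r'(\chi^u-R_1/r)\ge r'\psi.
\]
Where $\psi>0$, the $k$ exponents on $E$ are positive and $\chi_{k+1}<0$. There $\chi^\perp=\chi_{k+1}<0$, and so $\chi^h=\chi^e$. Where $\psi\le0$, we have $\chi^h\ge\min(\chi^e,0)\ge r'\psi$. Thus $\chi^h\ge r'\psi$ almost everywhere, and $\hat x\in S^h$. \qed

\subsection{Proof of Theorem \ref{thm:exponents}}

Let $\Sigma_E$ be the sum of the $k$ exponents on $E$, and let $\Upsilon=\Sigma_E-(\chi_1+\dots+\chi_{k-1})$.

\begin{lemma}\label{lem:exponents}
\textup{(a)} For every $x\in U$, every $p$ and almost every $k$-plane $E\subset T_xM$, some $\hat\mu\in\VVV(x,E)$ has $\int\Upsilon\,d\hat\mu\ge\lambda_{k,p}(x)$.

\textup{(b)} Define $\chi^e$ and $\chi^h$ using any coefficient $c\ge0$ in place of $1/(r-1)$. Then, almost everywhere for any invariant measure, $\chi^e\ge(1+c)\Upsilon-c\chi_k$, and $\chi^h=\chi^e$ on $\{\chi_{k+1}<0\}$.
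\end{lemma}

\begin{proof}
(a) Let $\pi_n$ be the orthogonal projection of $T_xM$ onto the span of the first $k$ singular directions of $D_xf^n$. Then
\[
|\det(\pi_n|_E)|\le\frac{|\det(D_xf^n|_E)|}{\|{\wedge^k}D_xf^n\|}\le1.
\]
For the rotation-invariant measure on planes, $\log|\det(\pi_n|_E)|$ is integrable and its distribution does not depend on $n$. By the Borel--Cantelli lemma it is $o(n)$ for almost every $E$. For such $E$, choose $\hat\mu$ along times that realize the upper limit in \eqref{eqn:lambdak}. Then
\[
\lambda_{k,p}(x)\le\int\Big(\log|\det(Df|_E)|-\tfrac1p\log\|{\wedge^{k-1}}Df^p\|\Big)\,d\hat\mu\le\int\Upsilon\,d\hat\mu,
\]
by the additive and subadditive ergodic theorems.

(b) The number $\Sigma_E-\chi^u$ is a sum of $k-1$ of the exponents of $f$, so $\chi^u\ge\Upsilon$. Both $\Sigma_E$ and $\Sigma_E-\chi^u+\chi^\perp$ are sums of $k$ of the exponents, so $(\chi^\perp-\chi^u)^+\le\chi_k-\Upsilon$. This gives the inequality. If $\chi_{k+1}<0$ and $\chi^e>0$, then $\chi^u>0$, and so $\chi^\perp=\chi_{k+1}<0$. This gives the last claim.
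\end{proof}

Let $x\in Z$ and choose $p$ with $\lambda_{k,p}(x)>R_k/r$. For almost every $E$, the lemma gives $\hat\mu\in\VVV(x,E)$ with
\[
\int\chi^e\,d\hat\mu\ge r'\big(\lambda_{k,p}(x)-R_k/r\big)>0.
\]
So $(x,E)\in S^e$. Under the extra hypothesis in part (a) of the theorem, $\chi^h=\chi^e$ almost everywhere for $\hat\mu$, and so $(x,E)\in S^h$. Theorem \ref{thm:A} and Fubini's theorem now give all three parts. \qed

\section{Proof of Theorem \ref{thm:sharp}}\label{sec:sharp-pf}

Part (3) will follow from Lemma \ref{lem:exponents} once we prove (2) in the form $\lambda_{k,1}(x)\ge1/r$. Indeed, the lemma then gives $\int\chi^h\,d\hat\mu\ge(1+c)/r-c$, which is zero for $c=1/(r-1)$ and positive for smaller $c$. We first treat $k=1$.

\subsection{A homoclinic loop}

Start with the vector field $\dot x=x$, $\dot y=-7y$ on $[-1,1]^2$. Fix a small $u_0>0$ and attach a strip in the plane that joins $\{1\}\times[-u_0,u_0]$ to $[-u_0,u_0]\times\{1\}$. Extend the field smoothly so that the strip is a flow box with coordinates $(\tau,u)\in[-5,5]\times[-u_0,u_0]$. In these coordinates the field is $\partial_\tau$, and $(-5,u)$ and $(5,u)$ are the points $(1,u)$ and $(u,1)$ of the square. The line $u=0$ is part of a homoclinic loop of the origin.

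Multiply the field by a smooth non-negative function that equals $1$ near the closed loop and is supported in the interior of the union of the square and the strip. Extend it by zero to $S^2$, and let $h$ be the time-one map. For small $u>0$, one trip around the loop is given by
\begin{equation}\label{eqn:trip}
h^n(\tau,u)=(\tau+n-10+\log u,\ u^7),
\end{equation}
provided the first coordinate on the right lies in $[-5,5]$.

The return map $u\mapsto u^7$ has no fixed point in $(0,u_0]$, so the flow has no closed orbits other than equilibria. By Poincar\'e recurrence and the Poincar\'e--Bendixson theorem, every ergodic measure of $h$ sits at an equilibrium. At the equilibria other than the origin we have $Dh=\Id$.

Put $\beta=1/(2r)$, $M=S^2\times\RR$, $U=S^2\times(-3,3)$ and $f_0(v,z)=(h(v),e^{-\beta}z)$. The origin of $S^2\times\{0\}$ is a saddle $O$ with exponents $1,-\beta,-7$.

\subsection{The perturbation}

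For $i\ge i_0$, with $i_0$ large, put $n_i=2^i$ and $K_i=e^{n_i/r}/n_i^2$. Let $\varphi_i\colon\RR\to[0,1]$ be the convolution of $\dist(\cdot,2\ZZ)$ with a fixed even mollifier, rescaled to have support in $[-1/n_i,1/n_i]$. Then $\varphi_i=\dist(\cdot,2\ZZ)$ at points whose distance from $\ZZ$ is at least $1/n_i$. Also $|\varphi_i'|\le1$ and $|\varphi_i^{(j)}|\le C_jn_i^j$. Set
\[
\psi_i(\tau)=\exp\big(10-n_i-\tau+\varphi_i(K_i\tau)\big).
\]
Let $\gamma_1(\tau,u)$ be smooth, supported in the interior of the strip, and equal to $1$ on $[-1,2]\times[-u_0/2,u_0/2]$. Let $\gamma_2$ be smooth, supported in $(e^{-\beta/3},e^{2\beta/3})$, and equal to $1$ on $I_0=[1,e^{\beta/3}]$. Define
\[
\Theta(\tau,u,z)=\Big(\tau,\ u+\sum_{i\ge i_0}\gamma_1(\tau,u)\,\gamma_2(e^{\beta n_i}z)\,\psi_i(\tau),\ z\Big)
\]
over the strip, and $\Theta=\Id$ elsewhere.

Since $e^{\beta n_i}\le n_iK_i$, the derivatives of order $j$ of the $i$th term are at most $C_je^{-n_i}(n_iK_i)^j$. By interpolation, its $C^r$ norm is at most $Ce^{-n_i}(n_iK_i)^r=Cn_i^{-r}$. So $\Theta$ is a $C^r$ diffeomorphism for large $i_0$. We put $f=f_0\circ\Theta$.

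Every invariant measure lives on $\{z=0\}$, where $f=f_0$ and $Df=Df_0$. So all ergodic measures are point masses, there is no SRB measure, and $R_1=1$.

\subsection{A set of positive volume}

Consider orbits that start with $z\in e^{-\beta n_{i_0}}I_0$, and label their starting time $n_{i_0}$. At time $n$ we have $z\in e^{-\beta n}I_0$. So $\gamma_2(e^{\beta n_i}z)$ equals $1$ when $n=n_i$, and $0$ otherwise. Suppose that at time $n_i$ the orbit is at $(\tau,u)\in[0,1]\times[0,e^{-3n_i}]$. By \eqref{eqn:trip}, at time $n_{i+1}=2n_i$ it is at
\begin{equation}\label{eqn:return}
\tau'=\varphi_i(K_i\tau)+\log\Big(1+\frac u{\psi_i(\tau)}\Big),\qquad u'=e^{7(\tau'-\tau-n_i+10)}.
\end{equation}

An \emph{$i$-curve} is a graph $u=u(\tau)$ over an interval in $[0,1]$ of length at least $\frac12$, with $0\le u\le e^{-3n_i}$ and $|du/d\tau|\le e^{-3n_i}$. Its \emph{laps} are its parts over those intervals $K_i^{-1}[j+1/n_i,\,j+1-1/n_i]$, $j\in\ZZ$, that lie in its domain. The laps omit a proportion at most $2/n_i+4/K_i$ of the domain.

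We have $\psi_i\ge e^{-n_i}$ and $|(\log\psi_i)'|\le1+K_i$ on $[0,1]$. So along an $i$-curve, the logarithm in \eqref{eqn:return} and its $\tau$-derivative are at most $e^{-n_i}$ in absolute value. On a lap, therefore, $|d\tau'/d\tau|$ is within $e^{-n_i}$ of $K_i$, and $\tau'$ covers an interval whose endpoints are within $e^{-n_i}$ of $1/n_i$ and $1-1/n_i$. Moreover $0<u'\le e^{77-7n_i}$ and $|du'/d\tau'|\le14u'$, so both are less than $e^{-3n_{i+1}}$. Thus each lap is mapped onto an $(i+1)$-curve.

Start from a segment $[0,1]\times\{u\}$ with $0\le u\le e^{-3n_{i_0}}$, and at each stage keep only the points that lie in laps. For large $i_0$, the derivative of the composed $\tau$-map through stage $i$ is within a factor $2$ of $\prod_{j=i_0}^iK_j$ in absolute value. The total length discarded is therefore at most $4\sum_{i\ge i_0}(2/n_i+4/K_i)<\frac12$. By Fubini's theorem, the points $(\tau,u,z)$ that are never discarded form a set $Z$ of positive volume.

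For $x\in Z$ and $n=n_{i+1}-n_{i_0}$ we have
\[
\|D_xf^n\|\ge C^{-1}\prod_{j=i_0}^iK_j=\exp\big(n/r-O(i^2)\big),
\]
so $\lambda_{1,1}(x)\ge1/r$. Between times $n_i$ and $n_{i+1}$ the orbit goes around the loop once, and spends a bounded time outside any given neighborhood of $O$. Hence $\VVV(x)=\{\delta_O\}$. This completes the case $k=1$.

\subsection{Higher index}

For $k\ge2$, choose a symmetric matrix $A\in SL(2,\ZZ)$ with an eigenvalue $e^{\vartheta}>\sup_U\|Df\|$; in particular $\vartheta>1$. Let $F$ be the product of $f$ with $k-1$ copies of $A$, acting on $U\times\mathbb T^{2k-2}$. Then $R_k(F)=1$, and
\[
\max_{0\le i<k}\|{\wedge^i}DF\|=e^{(k-1)\vartheta},\qquad\|{\wedge^k}D_{(x,y)}F^n\|\ge e^{(k-1)\vartheta n}\|D_xf^n\|.
\]
So $\lambda_{k,1}\ge1/r$ on $Z\times\mathbb T^{2k-2}$. The limit measures of points of this set live on $\{O\}\times\mathbb T^{2k-2}$, where $\chi_k=1$ and $\chi_{k+1}=-\beta$. Every invariant measure without zero exponents also lives on this torus. The torus meets each unstable manifold in a submanifold of codimension one, so $F$ has no SRB measure. \qed

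\end{document}
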